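\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V^2}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\EE}{\mathcal E}
\newcommand{\fq}{\mathfrak q}
\newcommand{\la}{\lessapprox}

\title{Optimal decay for the Euler--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that small irrotational solutions of the one-fluid Euler--Maxwell system in $\R^3$ obey the dispersive estimates of the linearized system. For every $2<p\le\infty$, smooth data which are small in a Sobolev space based on $L^{p'}$ give global solutions decaying like $t^{-3(\frac12-\frac1p)}$ in $L^p$. In particular the $L^\infty$ norm decays like $t^{-3/2}$, in spite of space-time resonances. These rates are optimal for every nonzero solution. No weight and no genericity condition on the sound speed are needed.
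\end{abstract}

\begin{quote}
\footnotesize\tableofcontents
\end{quote}

\section{Introduction}

\subsection{The Euler--Maxwell equation}

We consider a fluid of electrons moving in its own electromagnetic field, over a uniform background of ions. We use the normalization and the pressure law of Germain and Masmoudi~\cite{GM}. The density $1+n$, the velocity $u$ and the fields $E,B$ then solve
\begin{equation}\label{EM}
\left\{\begin{array}{l}
\partial_tu+u\cdot\nabla u=-c^2(1+n)\nabla n-E-u\times B,\\
\partial_tn+\nabla\cdot((1+n)u)=0,\\
\partial_tB+\nabla\times E=0,\\
\partial_tE-\nabla\times B=(1+n)u.
\end{array}\right.
\end{equation}
The speed of light is $1$, and $c\in(0,1)$ is the speed of sound.

\subsection{Vicinity of the equilibrium}

The constraints
\begin{equation}\label{constr}
n=-\nabla\cdot E,\qquad B=\nabla\times u
\end{equation}
are propagated by the flow, and we always assume them. The linearization at zero then consists of two Klein--Gordon equations, with speeds $c$ and $1$. It maps smooth data in $L^{p'}$ to solutions of size $t^{-3(\frac12-\frac1p)}$ in $L^p$. Since the speeds differ, the quadratic terms are resonant and cannot be removed by a normal form. Our question is whether they slow down the decay.

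\subsection{Obtained results}

\begin{thm}\label{main}
Let $0<c<1$, $1\le q<2$ and $\frac1p+\frac1q=1$. There are $N_0$ and $\epsilon_0>0$ with the following property. If the data satisfy \eqref{constr} and
$$
\epsilon:=\|(n_0,u_0,E_0,B_0)\|_{H^{N_0}}+\|(u_0,E_0)\|_{W^{N_0,q}}\le\epsilon_0,
$$
then \eqref{EM} has a unique solution in $C([0,\infty),H^{N_0})$, and
\begin{equation}\label{decay}
\|(n,u,E,B)(t)\|_{p}\lesssim\epsilon\,\jb t^{-3(\frac12-\frac1p)}.
\end{equation}
If the data lie in $H^N$ for an integer $N\ge N_0$, then
$$\sup_t\|(n,u,E,B)(t)\|_{H^N}\lesssim_N\|(n_0,u_0,E_0,B_0)\|_{H^N},$$
and the solution scatters in $H^s$ for all $s<N$. Finally, unless the data vanish,
$$\liminf_{t\to\infty}\ t^{3(\frac12-\frac1p)}\|(n,u,E,B)(t)\|_p>0.$$
\end{thm}

\begin{rem} Some comments on the hypotheses.
\begin{itemize}
\item They are translation invariant. They hold for data small in $\jb x^{-\sigma}H^{N_0}$ with $\sigma>3(\frac12-\frac1p)$. Thus any weight $\sigma>\frac32$ gives $t^{-3/2}$ in $L^\infty$. The $t^{-1/2}$ decay in $L^3$, obtained in \cite{GM} for $\sigma>1$, holds for $\sigma>\frac12$.
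\item For $q>\frac32$ the field $E_0$ may have a Coulomb tail, so the plasma need not be neutral.
\item The constants depend on $c$ and $q$, and $N_0$ is not optimized. The case $q=2$, where there is no decay to prove, is not treated.
\end{itemize}
\end{rem}

Most of the work concerns $q=1$. The solution is then written as an $\ell^1$ sum of localized waves. These waves start from arbitrary points, so every time resonance can be excited, and not only the space-time resonant ones. We measure the set where three such waves are in resonance (Lemma~\ref{three}), and this yields $t^{-3/2}$ with no loss. The other values of $q$ follow by interpolation with $L^2$ bounds.

\subsection{Decay for Euler--Maxwell and related models}

Guo~\cite{Guo} constructed global solutions of the Euler--Poisson system, where only one speed occurs. For Klein--Gordon systems with two speeds, Germain~\cite{Ge} identified the space-time resonances as the main obstacle. Germain and Masmoudi~\cite{GM} then proved global existence for \eqref{EM}, for generic $c$ and data with weight $\jb x^{1+}$. Their solutions decay like $t^{-1/2}$ in $L^3$, and their $H^N$ norm is $O(t^{C\epsilon})$.

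Ionescu and Pausader~\cite{IP} removed the genericity condition and the growth. They obtained the rate $t^{-1-1/100}$ in $L^\infty$ for localized neutral data. This is the closest result to ours, and we know of no better rate for \eqref{EM}. The later works on the two-fluid system~\cite{GIP}, on flows with vorticity~\cite{IL} and on general multispeed systems~\cite{Deng} also use weighted data and reach rates just above $t^{-1}$. Bernicot and Germain~\cite{BG} studied the decay of the second Picard iterate in resonant problems.

For unweighted data in nonresonant Klein--Gordon equations see \cite{Sch,HY}, and for a quadratic Schr\"odinger equation see \cite{BBC}. Non-neutral Euler--Poisson flows are treated in \cite{GMP}. Estimates like \eqref{decay} are known for some nonlinear Schr\"odinger equations, see for instance \cite{FKVZ}.

We borrow several ideas. Decomposing profiles according to their spatial scale comes from \cite{IP}. The use of Loomis--Whitney inequalities for resonant interactions comes from \cite{BHT,BH}, and we rely on the version proved by Duncan~\cite{Dun}. Spaces of bounded quadratic variation were brought to dispersive equations by Koch and Tataru, see \cite{HHK}. The integration by parts in time inside the acoustic energy estimate is that of \cite{GM}.

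\section{Notations}

\begin{itemize}
\item $\theta=\frac2q-1\in(0,1]$, so that $3(\frac12-\frac1p)=\frac{3\theta}2$.
\item We fix parameters $1\gg\gamma\gg\alpha\gg b\gg1/N_1\gg1/N_2\gg1/N_0$. Each is small depending on $c$, $q$ and the preceding ones. Exponents denoted by $C$ depend only on $c$.
\item $T,S,R,K,\mu_j$ are dyadic numbers $\ge1$. Given $T$, $\lambda$ is a dyadic number comparable to $T^{1/N_2}$.
\item $A\la A'$ means $A\lesssim T^{Cb}A'$. This absorbs $\log T$ and $\lambda^{CN_1}$. A quantity is \emph{negligible} if it is $O(T^{-M})$ for every $M$.
\item $\varphi$ is a smooth radial cutoff, equal to $1$ on the unit ball and supported in its double. We set $P_{\le K}=\varphi(D/K)$, $P_1=P_{\le1}$, and $P_K=P_{\le K}-P_{\le K/2}$ for $K>1$.
\item $I_1=[0,2]$ and $I_T=[T/2,2T]$ for $T>1$. The functions $\chi_T$ form a smooth dyadic partition of unity on $[0,\infty)$, with $\chi_T$ supported in $I_T$.
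\item A \emph{mode} is a pair $\nu=(\varepsilon_\nu,c_\nu)\in\{\pm1\}\times\{c,1\}$, and $\omega_\nu(\xi)=\varepsilon_\nu\sqrt{1+c_\nu^2|\xi|^2}$. It is \emph{acoustic} if $c_\nu=c$ and \emph{Maxwell} if $c_\nu=1$. Its \emph{surface} is the graph $\tau=\omega_\nu(\xi)$. For modes $\nu_j$ we write $\varepsilon_j,c_j,\omega_j$.
\item A \emph{Mikhlin symbol} satisfies $|\partial^\beta m(\xi)|\lesssim_\beta|\xi|^{-|\beta|}$.
\item For $f$ with values in a Hilbert space, $\|f\|_{\VV}=\sup_t\|f(t)\|+\sup_{(t_i)}(\sum_i\|f(t_{i+1})-f(t_i)\|^2)^{1/2}$, where $(t_i)$ is increasing. We set $\|w\|_{\VV_\nu}=\|e^{it\omega_\nu(D)}w\|_{\VV(L^2)}$.
\end{itemize}

\section{Two formulations of the system}

\subsection{A formulation for energy estimates}

The unknown $U=(cn,u,E,B)$ solves the symmetric hyperbolic system
\begin{equation}\label{Ueq}
\partial_tU=\mathcal LU-\mathcal A(U)U+(0,-u\times B,nu,0).
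\end{equation}
Here $\mathcal L$ is skew-adjoint with constant coefficients, and
$$\mathcal A(U)(f,g,E',B')=(u\cdot\nabla f+cn\nabla\cdot g,\ u\cdot\nabla g+cn\nabla f,\ 0,\ 0).$$
Local existence, uniqueness and persistence of regularity in $H^N$ are classical~\cite{Kato}.

Let $\pi_\nu(\xi)$ be the orthogonal projection on the eigenspace of the symbol of $\mathcal L$ for the eigenvalue $-i\omega_\nu(\xi)$. It is a Mikhlin symbol, and \eqref{constr} gives $U=\sum_\nu\pi_\nu(D)U$. For an acoustic mode the eigenspace is spanned by
\begin{equation}\label{eig}
\Big(\frac{c|\xi|}{\omega_\nu},\frac\xi{|\xi|},\frac{i\xi}{\omega_\nu|\xi|},0\Big)=\Big(\varepsilon_\nu,\frac\xi{|\xi|},0,0\Big)+O(|\xi|^{-1}).
\end{equation}
For a Maxwell mode, $n=0$, $\xi\cdot u=0$ and $|u|=|B|/|\xi|$.

\subsection{A formulation for decay estimates}

Let $V=(u,E)$, so that $U=JV:=(-c\nabla\cdot E,u,E,\nabla\times u)$. The system is equivalent to $\partial_tV=LV+\QQ(V,V)$, with no constraint, where $\QQ$ is symmetric bilinear and
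$$
LV=(-E+c^2\nabla\nabla\cdot E,\ u+\nabla\times\nabla\times u),\quad
\QQ(V,V)=\big(-\tfrac12\nabla(u\cdot u+c^2(\nabla\cdot E)^2),\ -u\,\nabla\cdot E\big).
$$
The group $e^{tL}$ is unitary for the norm $\|V\|_{\HH^k}=\|JV\|_{H^k}$ and propagates supports at speed at most $1$. Moreover $e^{tL}=\sum_\nu e^{-it\omega_\nu(D)}\Pi_\nu(D)$, where $J\Pi_\nu=\pi_\nu J$ and $\jb\xi^{-1}\Pi_\nu$ is a Mikhlin symbol. We write
$$\II F(t)=\int_0^te^{(t-s)L}F(s)\,ds.$$

\section{The geometry of resonances}\label{secgeo}

\subsection{Resonant triples}

Fix three modes. For $\xi_3=\xi_1+\xi_2$ put
$$\Phi=\omega_3(\xi_3)-\omega_1(\xi_1)-\omega_2(\xi_2),\qquad m_j=\omega_j/c_j^2,\qquad v_j=\nabla\omega_j(\xi_j)=\xi_j/m_j.$$

\begin{lem}\label{triple}
There is $c_0>0$ such that the following holds if $\mu\ge1$, $\min|\xi_j|\le\mu$ and $|\Phi|\le c_0/\mu$. One of the $|\omega_j|$, that of the \emph{parent}, is the sum of the other two up to $|\Phi|$. The parent is a Maxwell wave, at least one of the two \emph{daughters} is acoustic, and
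\begin{equation}\label{mass}
|m_3-m_1-m_2|\gtrsim\min_j|\omega_j|.
\end{equation}
If $\Phi=0$, the velocity of the parent differs from those of both daughters.
\end{lem}

\begin{proof}
The numbers $\omega_3,-\omega_1,-\omega_2$ cannot have the same sign, which identifies the parent. For three equal speeds one has the classical bound $|\Phi|\gtrsim1/\mu$. It remains true if the speeds of the daughters are increased. So some daughter has a smaller speed than the parent. Since $c^{-2}>1$, \eqref{mass} follows. Finally $|\omega_j|=(1-|v_j|^2/c_j^2)^{-1/2}$. A daughter with the velocity of the parent would thus have $|\omega|$ at least as large, which is impossible.
\end{proof}

\subsection{Waves issued from points}

Fix sources $y_1,y_2$ at time $0$ and an observation point $(t,x_0)$. For $z=(s,x)$ set
$$v_j(z)=\frac{x-y_j}s\quad(j=1,2),\qquad v_3(z)=\frac{x_0-x}{t-s},\qquad e_j=(1,v_j).$$
Where $|v_j(z)|<c_j$, let $\zeta_j(z)=(\omega_j,\xi_j)$ be the point of the $j$-th surface with velocity $v_j(z)$. We identify it with the covector $\omega_j\,ds-\xi_j\cdot dx$. These fields are invariant under dilations of space-time. In this section we take $\frac14\le s\le4$.

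Put $a_j=|\omega_j|/s$ for $j=1,2$, $a_3=|\omega_3|/(t-s)$, and
$$H_j=\zeta_j^2-ds^2+c_j^{-2}|dx|^2.$$
By the reverse Cauchy--Schwarz inequality, the quadratic form $H_j$ is nonnegative, with kernel $\R e_j$. Direct differentiation gives
\begin{equation}\label{der}
D\zeta_j=-\varepsilon_ja_jH_j,\quad da_j=-\varepsilon_ja_j^2\zeta_j\quad(j=1,2),\qquad D\zeta_3=\varepsilon_3a_3H_3,\quad da_3=\varepsilon_3a_3^2\zeta_3.
\end{equation}
We shall use two general facts.

\medskip\noindent\underline{Uniformity.}
Let $\mu\ge2$. At a point where $|\xi_j|\le\mu$ and $t-s\ge1/\mu$, the derivatives of any fixed order of these fields are $O(\mu^C)$. They are continuous semialgebraic functions of $(s,v_1,v_2,v_3,(t-s)^{-1})$, which ranges over a compact set if we allow $t=\infty$.

Suppose that at each point of these sets, one of finitely many continuous semialgebraic functions is positive. The minimum of their maximum is a positive semialgebraic function of $\mu$, hence is at least $\mu^{-C}$ \cite[\S2.6]{BCR}. So the nondegeneracy conditions below hold with lower bounds $\mu^{-C}$, and persist on balls of radius $\mu^{-C'}$. We call these \emph{small balls}. The same applies with further bounded parameters, or under a constraint such as $|v_1-v_2|\ge1/\mu$.

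\medskip\noindent\underline{Hyperbolas.}
Along a line through $z$, the field $\zeta_j$ is constant if the direction is $e_j(z)$. Otherwise it describes a regular arc of a hyperbola centred at the origin. By B\'ezout's theorem, a polynomial of degree at most $2$ that vanishes to order $5$ along this arc vanishes on both branches.

\begin{lem}\label{two}
(i) Suppose that $\zeta_1(z)+\zeta_2(z)$ lies on the third surface, and has velocity $v_*$ there. Then the derivative of $\zeta_1+\zeta_2$ in the direction $e_*=(1,v_*)$ is nonzero. Up to sign, it is the differential of $z\mapsto\Phi(\xi_1(z),\xi_2(z))$.

(ii) Let $\zeta_*$ be a fixed point of any of the surfaces, with velocity $v_*\neq v_j(z)$. Let $\Gamma=\tau^2-k^2|\xi|^2$ with $k\in\{c,1\}$. Then $\Gamma(\zeta_*\pm\zeta_j)-1$ vanishes at $z$ to order at most $4$ in the direction $(1,v_*)$.
\end{lem}

\begin{proof}
(i) The last assertion holds because $D(\zeta_1+\zeta_2)$ is symmetric. Suppose that $(\omega_1H_1+\omega_2H_2)e_*=0$. If the third wave is the parent, then $\omega_1\omega_2>0$, so $v_*=v_1$. This contradicts Lemma~\ref{triple}.

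Otherwise $v_1\ne v_2$, and the covector $\omega_1H_1e_*=-\omega_2H_2e_*$ annihilates $e_1$ and $e_2$. If $\xi_1,\xi_2$ are collinear, it also annihilates $e_*$. Then $v_1=v_*=v_2$, a contradiction. If they are independent, write the equation as
$$h_1\zeta_1+h_2\zeta_2=\Big(\omega_3,\frac{m_1+m_2}{m_3}(\xi_1+\xi_2)\Big),\qquad h_j=\omega_j\zeta_j(e_*).$$
The spatial part gives $h_1=h_2=(m_1+m_2)/m_3$. The time part shows that this number is $1$, against \eqref{mass}.

(ii) Otherwise $\Gamma(\zeta_*\pm\zeta)=1$ for all $\zeta$ in a hyperbola symmetric about the origin. On it, $\Gamma(\zeta)+\Gamma(\zeta_*)=1$ and $\Gamma(\zeta,\zeta_*)=0$. If $k\ne c_j$, the first identity makes $|\xi|$ constant on a hyperbola, which is absurd. If $k=c_j$, then $\zeta_*$ is a nonzero null vector orthogonal to a timelike one, which is also absurd.
\end{proof}

\subsection{Three waves}

Let $\Xi=\zeta_1+\zeta_2-\zeta_3$ and $\mathcal D=\{\frac14\le s\le4,\ t-s\ge1/\mu,\ |x-y_1|\le100\}$. Put $\Delta(z)=\min(1,|\Xi(z)|)$ where the three $\xi_j(z)$ are defined and at most $\mu$ in size. Put $\Delta(z)=1$ elsewhere.

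\begin{lem}\label{three}
There is a partition $\mathcal D=\mathcal D'\cup\mathcal D''$ such that, for all $\delta,\rho>0$, $v\in\R^3$ and $j=1,2$,
$$|\mathcal D'\cap\{\Delta\le\delta\}|\lesssim\mu^C\delta^{9/4},\qquad|\mathcal D''\cap\{\Delta\le\delta,\ |v_j-v|\le\rho\}|\lesssim\mu^C\delta^2\rho^{5/4}.$$
The set $\mathcal D''$ is empty unless $\mu^{-C}\le|y_1-y_2|\le8$.
\end{lem}

\begin{proof}
Let $H=-D\Xi=\sum\varepsilon_ja_jH_j$ and $\Theta=\sum\varepsilon_ja_j/c_j^2$. If the spatial vector $\mathbf n$ is orthogonal to $y_2-y_1$ and $x_0-y_1$, then
\begin{equation}\label{normal}
\Xi(\mathbf n)=-\Theta\,(x-y_1)\cdot\mathbf n.
\end{equation}
Let $x_\perp$ be the projection of $x$ orthogonally to $y_2-y_1=s(v_1-v_2)$. We claim that one of the following holds at each zero of $\Xi$.
\begin{itemize}
\item[(1)] $H$ has rank at least $3$.
\item[(2)] $v_1\ne v_2$, $H$ has rank at least $2$, and $\Xi$ vanishes to order at most $4$ in each of the directions $e_1,e_2$.
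\item[(3)] $v_1\ne v_2$, and there are unit vectors $X,Y\in\R^4$ such that $(\Xi(X),\Theta,x_\perp)$ are local coordinates, in which the Hessian of $\Xi(Y)$ with respect to $x_\perp$ is definite.
\end{itemize}

\noindent\underline{Rank at least two.}
We may take $\varepsilon_3=1$. If $\varepsilon_1=\varepsilon_2=1$, then $H\ge a_1H_1$ and (1) holds. Otherwise, by symmetry, wave $1$ is the parent and $\varepsilon_2=-1$. So $v_1\neq v_2$.

In the direction $e_1$, the sum $\zeta_1+\zeta_2$ describes a regular arc of a hyperbola centred at $\zeta_1\ne0$. Meanwhile $\zeta_3$ is constant, or stays on a hyperbola centred at $0$. If $\Xi$ vanished to order $5$, the first hyperbola would satisfy the equations of the second, although their centres differ. The direction $e_2$ is treated in the same way. Hence (2) holds unless $H$ has rank at most one.

\medskip\noindent\underline{Rank one.}
In this paragraph we replace $\zeta_2$ by $-\zeta_2$. Then all $\omega_j$ are positive, $\zeta_1=\zeta_2+\zeta_3$, $c_1=1$, and
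$$H=G-A\,ds^2+\Theta|dx|^2,\qquad G=a_1\zeta_1^2-a_2\zeta_2^2+a_3\zeta_3^2,\qquad A=a_1-a_2+a_3>0.$$
A spatial vector orthogonal to all $\xi_j$ is an eigenvector of $H$ with eigenvalue $\Theta$, and is orthogonal to $e_2$. Also $H(e_2,e_2)>0$. So rank one forces $\Theta=0$ and $G\ge A\,ds^2$. In particular $ds$ lies in the range of $G$, hence in the span of $\zeta_2,\zeta_3$. The $\xi_j$ do not all vanish. It follows that they are collinear and that $\zeta_2,\zeta_3$ are independent.

In this basis, $\det G=a_1a_3-a_2(a_1+a_3)\ge0$. Thus $a_2<a_3$, and $\Theta=0$ then forces $c_2=c$ and $c_3=1$. After multiplication by a common positive constant, $(a_1,a_2,a_3)=(\sigma,c^2,1-\sigma)$ at our point, with $0<\sigma<1$. Then
\begin{equation}\label{ratio}
\frac{\omega_1}{\omega_2}=\frac\sigma{c^2},\qquad G=(\sigma-c^2)\zeta_1^2+2c^2\zeta_1\zeta_3+(1-\sigma-c^2)\zeta_3^2,\qquad\det G=\sigma(1-\sigma)-c^2.
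\end{equation}
Suppose that $\det G=0$. Then $G=(\sigma\zeta_1+(1-\sigma)\zeta_3)^2$, so $\sigma\xi_1+(1-\sigma)\xi_3=0$. Also $\omega_3=\sigma\omega_1$ by \eqref{ratio}. Hence $v_3=-v_1/(1-\sigma)$, which gives $\omega_3\ge\omega_1$, a contradiction. So $\det G>0$.

Let $Y$ be a unit vector of $\ker H$ in the plane spanned by $e_1,e_2$. We show that $d\Theta(Y)\ne0$. By \eqref{der}, $d\Theta$ is a nonzero multiple of
$$\sigma^2\zeta_1-c^2\zeta_2-(1-\sigma)^2\zeta_3=(\sigma^2-c^2)\zeta_1-((1-\sigma)^2-c^2)\zeta_3.$$
The last two coefficients are not both zero, since $\det G>0$. If $d\Theta(Y)=0$, then $(\zeta_1(Y),\zeta_3(Y))$ is a nonzero multiple of $((1-\sigma)^2-c^2,\sigma^2-c^2)$. By \eqref{ratio}, $GY$ is then a nonzero multiple of
$$(\det G)\big((1-\sigma)\zeta_1+\sigma\zeta_3\big).$$
But $GY=A\,ds(Y)\,ds$. So $(1-\sigma)\xi_1+\sigma\xi_3=0$, that is $\xi_1=\sigma\xi_2$. With \eqref{ratio} this says $v_1=v_2$, which is excluded.

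Take $X=e_2$. The differential of $\Xi(X)$ is nonzero and has kernel $\ker H$, so $(\Xi(X),\Theta,x_\perp)$ are coordinates. The points $y_1,y_2,x_0$ are collinear, so \eqref{normal} holds for all transverse $\mathbf n$. As $D\Xi$ is symmetric, the transverse Hessian of $\Xi(Y)$ is $-d\Theta(Y)$ times the identity. It is unchanged in the new coordinates, because $d(\Xi(Y))=0$ and the differentials of $\Xi(X)$ and $\Theta$ vanish on transverse vectors. This proves (3), and the claim.

\medskip\noindent\underline{Measure estimates.}
By uniformity, $\mathcal D\cap\{\Delta\le\mu^{-C}\}$ is covered by $\mu^{C}$ small balls, on each of which one of (1), (2), (3) holds quantitatively. Let $\mathcal D''$ be the part of $\mathcal D$ covered by the balls of type (2). The last assertion of the lemma follows. Both bounds are trivial for $\delta\ge\mu^{-C}$, so we work on one ball. We omit powers of $\mu$ and use \eqref{sublevel}.

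In case (1) the measure is $O(\delta^3)$.

In case (3), the part where $|\Theta|\le\delta^{1/4}$ has measure $O(\delta\cdot\delta^{1/4}\cdot\delta)$. The three factors come from the coordinates $\Xi(X)$, $\Theta$ and $x_\perp$. On the other part, \eqref{normal} confines $x\cdot\mathbf n$ to an interval of length $O(\delta^{3/4})$, for a fixed unit transverse vector $\mathbf n$. The bound on $\Xi(Y)$ confines the remaining transverse coordinate to a set of length $O(\delta^{1/2})$. The measure is $O(\delta\cdot\delta^{3/4}\cdot\delta^{1/2})$.

In case (2), $\{|\Xi|\le\delta\}$ meets each ball of radius $\rho$ in measure $O(\delta^2\rho^2)$. This settles $\rho\ge\mu^{-C}$. For smaller $\rho$, the set $\{|v_j-v|\le\rho\}$ is a tube of width $O(\rho)$ around a line with direction close to $e_j$. On this line $|\{|\Xi|\le h\}|\lesssim h^{1/4}$ for all $h$. If $\delta\le\rho$, our set is therefore covered by $O(\rho^{-3/4})$ balls of radius $\rho$. If $\rho\le\delta$, its measure is $O(\rho^3\delta^{1/4})$. Both cases give $\delta^2\rho^{5/4}$.
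\end{proof}

\section{The a priori estimates and plan of the proof}

\subsection{The spaces}

Let $X_0$ be the space of continuous $W:[0,\infty)\to\HH^{N_1}$, normed by $\|e^{-tL}W\|_{\VV(\HH^{N_1})}$.

\begin{df}
An \emph{atom} of scale $S$ and centre $y$ is a function $W=e^{tL}W(0)+\II F$ with the following properties. The source $F$ is supported in $I_S\times B(y,S)$. The datum $W(0)$ is supported in $B(y,1)$, and vanishes if $S>1$. Finally, for all $t\geq0$,
$$\|F\|_{L^1\HH^{N_1}}\le S^{-1/4},\qquad\|W(t)\|_{\HH^{N_1}}\le S^{-1+\alpha},\qquad\|W(t)\|_{W^{2,\infty}}\le S^b\jb t^{-3/2}.$$
\end{df}

Atoms form a bounded subset of $X_0$. Let $X_1\subset X_0$ be the Banach space of their $\ell^1$ combinations. For $\theta<1$ let $X_\theta=[X_0,X_1]_\theta$ be the complex interpolation space. Linear and bilinear maps can be interpolated between these spaces \cite[Theorem 4.4.1]{BL}.

A partition of unity at unit scale and \eqref{disp} give, for $F$ supported in $t\in I_T$,
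\begin{equation}\label{L1}
\begin{aligned}
\|e^{tL}f\|_{X_1}+\sup_t\jb t^{3/2}\|e^{tL}f\|_{W^{2,\infty}}&\lesssim\|f\|_{W^{2N_1,1}},\\
\|\II F\|_{X_1}+\sup_t\jb t^{3/2}\|\II F\|_{W^{2,\infty}}&\lesssim T^2\|F\|_{L^1W^{2N_1,1}}.
\end{aligned}
\end{equation}
Interpolating the operator $e^{tL}\jb D^{-2N_1-1}$ between $L^1$ and $L^2$, we get $\|e^{tL}V_0\|_{X_\theta}\lesssim\epsilon$. We also get \eqref{decay} for the linear solution.

\subsection{The estimates}

Define
$$D_T(W,W')=\II\big[\chi_T\QQ(P_{\le\lambda}W,P_{\le\lambda}W')\big].$$
Split $D_T=D_T^{\rm near}+D_T^{\rm far}$, where the first term has the extra factor $\varphi((t-s)/T^{1-3\gamma})$ in the Duhamel integral.

\begin{prop}\label{bil}
Let $W,W'$ have norm at most one in the spaces indicated on the right. Then
\begin{align}
\textstyle\sum_T\|D_T(W,W')(t)\|_{W^{2,\infty}}&\lesssim\jb t^{-3/2}&&(X_1\times X_1),\label{b1}\\
\|D_T^{\rm near}(W,W')(t)\|_{W^{2,\infty}}&\lesssim T^{-\gamma/4}\jb t^{-3/2}&&(X_1\times X_1),\label{b2}\\
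\|D_T(W,W')\|_{X_1}&\lesssim T^{-b},\quad\|D_T(W,W')(t)\|_{\HH^0}\lesssim T^{-1+\alpha}&&(X_1\times X_1),\label{b3}\\
\|D_T(W,W')(t)\|_{\HH^0}&\lesssim T^{-\frac12-\frac1{30}}&&(X_1\times X_0),\label{b4}\\
\|D_T(W,W')\|_{X_0}&\lesssim T^{b^2}&&(X_0\times X_0).\label{b5}
\end{align}
\end{prop}

\begin{prop}\label{energy}
Let $U=JV$ be a solution on $[0,t_*]$ with $\sup_t\|U\|_{H^{N_0}}\le1$. Assume that $V$ is the restriction of an element of $X_\theta$ of norm at most one. Then $\sup_t\|U\|_{H^N}\lesssim_N\|U_0\|_{H^N}$ for every integer $N\ge N_0$.
\end{prop}

The plan is as follows.
\begin{itemize}
\item The decay estimates \eqref{b1} and \eqref{b2} are proved in Section~\ref{secdecay}.
\item The estimates \eqref{b3}--\eqref{b5} are proved in Section~\ref{secloc}.
\item Proposition~\ref{energy} is proved in Sections~\ref{secmax} and~\ref{secac}.
\item Scattering and the lower bound are proved in Section~\ref{secscat}.
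\end{itemize}
We first deduce the rest of the theorem.

\subsection{Global existence}

Assume that $\|U\|_{H^{N_0}}\le\epsilon^{2/3}$ on $[0,t_*]$. On this interval,
\begin{equation}\label{fix}
V=e^{tL}V_0+\sum_T\II F_T+\sum_TD_T(V,V),
\end{equation}
where $F_T=\mathbf 1_{[0,t_*]}\chi_T[\QQ(V,V)-\QQ(P_{\le\lambda}V,P_{\le\lambda}V)]$. Each product in $F_T$ has a factor of frequency above $\lambda$. Since $N_0\gg N_2$, the Cauchy--Schwarz inequality gives $\|F_T\|_{L^1W^{2N_1,1}}\lesssim\epsilon^{4/3}T^{-10}$. So the first two terms of \eqref{fix} are $O(\epsilon)$ in $X_\theta$, and satisfy \eqref{decay}.

By \eqref{b3} and \eqref{b5}, the map $D_T:X_\theta\times X_\theta\to X_\theta$ has norm $O(T^{-\theta b/2})$. Regard the $F_T$ as given. Then \eqref{fix} has a solution of size $O(\epsilon)$ in $X_\theta$, by contraction. It coincides with $V$ on $[0,t_*]$ by Gronwall's lemma, since the truncated nonlinearity is locally Lipschitz on $\HH^{N_1}$. Proposition~\ref{energy} now gives $\|U\|_{H^{N_0}}\lesssim\epsilon$, which improves the assumption.

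Hence the solution is global, \eqref{fix} holds with $t_*=\infty$, and $\|V\|_{X_\theta}\lesssim\epsilon$. The $H^N$ bounds follow from Proposition~\ref{energy}.

\subsection{The decay rate}

For $q=1$, \eqref{decay} follows from \eqref{b1}. Let now $0<\theta<1$, so that $\frac1p=\frac{1-\theta}2$. From \eqref{b3}--\eqref{b5}, the operators $D_T^{\rm near}$ and $D_T^{\rm far}$ inherit the $\HH^0$ bounds of $D_T$, since the extra time cutoff has bounded variation. Interpolating with \eqref{b2},
$$\|JD_T^{\rm near}(V,V)(t)\|_p\lesssim\epsilon^2T^{b^2-\theta\gamma/4}\jb t^{-3\theta/2}.$$
For the far part, interpolate the $\HH^0$ bounds in one argument at a time. The bounds \eqref{b3}, \eqref{b4}, \eqref{b5} receive the weights $\theta^2$, $2\theta(1-\theta)$, $(1-\theta)^2$. Therefore
$$\|JD_T^{\rm far}(V,V)(t)\|_2\lesssim\epsilon^2T^{-\theta-\theta(1-\theta)/15+\alpha}.$$
On $X_0\times X_0$ the source and many of its derivatives are bounded in $L^1$. So \eqref{disp} bounds $JD_T^{\rm far}(t)$ in $L^\infty$ by $T^{1+5\gamma}\jb t^{-3/2}$. Interpolating with \eqref{b1} and \eqref{b2},
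$$\|JD_T^{\rm far}(V,V)(t)\|_\infty\lesssim\epsilon^2T^{1-\theta+5\gamma}\jb t^{-3/2}.$$
H\"older's inequality gives
$$\|JD_T^{\rm far}(V,V)(t)\|_p\lesssim\epsilon^2T^{6\gamma-\theta(1-\theta)^2/15}\jb t^{-3\theta/2}.$$
Both $L^p$ bounds are summable in $T$. This proves \eqref{decay}.

\section{Cutting atoms into packets}

For bounded $T$, the estimates of Proposition~\ref{bil} follow from \eqref{L1}. From now on $T$ is large. If $m$ is a Mikhlin symbol supported in $|\xi|\lesssim\lambda$, then
\begin{equation}\label{mikh}
\|m(D)f\|_\infty\lesssim\log T\,\|f\|_\infty+T^{-3}\|f\|_2.
\end{equation}
Indeed each dyadic piece of $m$ has an integrable kernel, and Bernstein's inequality applies below the frequency $T^{-2}$.

\subsection{Packets and rough waves}

We consider functions $w$ of frequency $\lesssim\lambda$ such that $\|w(s)\|_\infty\la T^{-3/2}$ for $s\in I_T$. Given a mode, we call $w$ a \emph{packet} of scale $R\le T^{1-\gamma}$ and centre $y$ if
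$$w=e^{-is\omega(D)}g(\cdot-y),\qquad\|\jb{x/R}^Mg\|_2\lesssim_MR^{-1+\alpha}\quad\text{for all }M.$$
We call it \emph{rough} if
$$\|w\|_{L^\infty L^2}\lesssim T^{-1+2\gamma},\qquad\|(\partial_s+i\omega(D))w\|_{L^1L^2}\lesssim T^{-1/5}.$$

\begin{lem}\label{cut}
Let $W$ be an atom with centre $y$, let $\mu_1\le\lambda$ and $|\beta|\le2$. For $s\in I_T$, each component of $\mu_1^{N_1-3}\partial^\beta P_{\mu_1}\Pi_\nu W$ is the sum of a rough wave and of packets with centre $y$. There is at most one packet of each dyadic scale, and all frequencies are at most $2\mu_1$.
\end{lem}

\begin{proof}
We may assume $S\le2T$, since otherwise $W=0$ on $I_T$. All the $L^\infty$ bounds then follow from \eqref{mikh}. If $S>T^{1-\gamma}$, the whole function is rough.

Otherwise $W=e^{sL}f$ on $I_T$, where $f$ is supported in $B(y,5S)$ and $\|f\|_{\HH^{N_1}}\le S^{-1+\alpha}$. If $\mu_1>1$ the symbol is smooth, and we have a packet of scale $S$. If $\mu_1=1$, let $R_*$ be the largest dyadic number not exceeding $T^{1-\gamma}$, and write
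$$1=(1-\varphi(S\xi))+\sum_{S<R\le R_*}(\varphi(R\xi/2)-\varphi(R\xi))+\varphi(R_*\xi).$$
The first term gives a packet of scale $S$. Taking $y=0$, we have $|\partial^{\beta'}\widehat f|\lesssim S^{|\beta'|+\frac12+\alpha}$. So the term of index $R$ has weighted norms $O(R^{-3/2}S^{\frac12+\alpha})=O(R^{-1+\alpha})$. By the same bound, the last term is rough.
\end{proof}

\subsection{Tubes}

Let $w$ be a packet, let $\max(R/T,T^{-1/2})\le\delta\le1$, and put $r=T\delta$. Thus $r\ge R$ and $r\ge1/\delta$. Take a smooth partition of unity by frequency cubes $Q$ of side $\delta$, and write $w=\sum w_Q$. Let $\xi_Q$ be the centre of $Q$, $\zeta_Q$ the point of the surface above it, and $v_Q$ its velocity. Define
$$c_Q=\sup_{s\in I_T}\sum_{|\beta|\le M}\delta^{-|\beta|}\Big\|\Big\langle\frac{x-y-sv_Q}r\Big\rangle^M\partial_{s,x}^\beta\big(e^{i\zeta_Q(z)}w_Q\big)\Big\|_{L^2_x}.$$
Put $\rho=\max(\delta,1/R)$, and group the cubes $Q$ into cubes $\widetilde Q$ of side comparable to $\rho$. For every $M$ we have
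\begin{equation}\label{cQ}
\sum_Qc_Q^2\lesssim R^{-2+2\alpha},\qquad\sum_{\widetilde Q}\max_{Q\subset\widetilde Q}c_Q^2\lesssim(\delta/\rho)^3R^{-2+2\alpha},\qquad c_Q\la\delta^{3/2}.
\end{equation}
Indeed, on $Q$ we have $s|\nabla\omega-v_Q|\lesssim r$, and also $s\lesssim r^2$. Plancherel's theorem therefore gives
$$c_Q\lesssim\sum_{|\beta|\le M}R^{-|\beta|}\|\partial^\beta\widehat g\|_{L^2(2Q)}.$$
This proves the first bound. The second follows by the Sobolev inequality on cubes of side $1/R$. For the third, use the $L^\infty$ bound of $w$ where $|x-y-sv_Q|\le T^br$. The rest is negligible, by the first bound with a larger $M$.

We also use a smooth partition of unity $\psi_\fq$ by space-time cubes $\fq$ of side $r$. The fields of Section~\ref{secgeo} are always evaluated after dividing space-time by $T$, so that these cubes have side $\delta$.

\section{Decay estimates}\label{secdecay}

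It suffices to prove \eqref{b1} and \eqref{b2} for two atoms, with centres $y_1,y_2$. Split the source of $D_T$ by a smooth partition of unity $\psi_y$ adapted to balls $B(y,T)$. By finite speed of propagation, the terms with $|y-y_1|>10T$ have a negligible sum in $W^{2N_1,1}$. They are covered by \eqref{L1}. There remain $O(1)$ sources
\begin{equation}\label{source}
F=\chi\,\QQ(P_{\le\lambda}W,P_{\le\lambda}W'),\qquad\chi=\chi_T(s)\psi_y(x).
\end{equation}
Decompose the inputs into frequencies $\mu_1,\mu_2$, apply Lemma~\ref{cut}, and put $\mu=100\max(\mu_1,\mu_2)$. Output frequencies above $\mu/10$ are negligible. So, for $|\beta|\le2$, $\partial^\beta\II F(t,x_0)$ is a sum, with coefficients $O(\mu^{C-N_1})$, of integrals
$$\JJ=\int_0^t\!\!\int\chi\,w_1w_2w_3\,dx\,ds,\qquad w_3=\int e^{i((x_0-x)\cdot\xi-(t-s)\omega_3(\xi))}m(\xi)\,d\xi.$$
Here $m$ is a Mikhlin symbol supported in $|\xi|\le\mu/2$, and $t\ge T/2$. We shall prove that
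\begin{equation}\label{goal}
|\JJ|\lesssim\mu^Ct^{-3/2}\Big(T^{-\gamma/20}+(R_1R_2)^{-1/10}\,\mathbf 1_{\mu^{-C}T\le|y_1-y_2|\le8T}\Big).
\end{equation}
The second term occurs only for two packets, of scales $R_1,R_2$. For fixed atoms and fixed $\mu$, it is present for $O(\log\mu)$ values of $T$. Hence \eqref{goal} implies \eqref{b1}. The bound \eqref{b2} will follow from \eqref{near1} and \eqref{near2}.

\subsection{Two packets, close to the observation time}

Assume $R_1\ge R_2$. Let $\ell_0=\mu^{-3}T/C_0$ with $C_0$ large. Fix $s$ with $1\le\ell:=t-s\le2\ell_0$, so that $t\sim T$. Decompose the three waves into cubes of side $\delta=\max(R_1/T,\ell^{-1/2})$. We claim that only $\la1$ cubes $Q_3$ contribute more than a negligible amount to $\int\chi w_1w_2w_3\,dx$.

Set aside the $O(1)$ cubes $Q_3$ near the origin. By \eqref{cQ} and \eqref{kernel}, a contributing triple satisfies $|\xi_{Q_1}+\xi_{Q_2}-\xi_{Q_3}|\la\delta$, and there is a point $x$ with $|v_j(s,x)-v_{Q_j}|\la\delta$ for all $j$. Frequency is an $O(\mu^3)$-Lipschitz function of velocity. So two such triples satisfy
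$$|\xi_{Q_3}-\xi_{Q_3'}|\lesssim\mu^3\frac{|x-x'|}T+T^{Cb}\delta\lesssim\frac{\mu^3\ell}T|\xi_{Q_3}-\xi_{Q_3'}|+T^{Cb}\delta.$$
The first term on the right is absorbed, which proves the claim.

For each cube, $\|w_{3,Q}\|_2\lesssim\delta^{3/2}$, and $\|\chi w_{3,Q}\|_1\la\ell^{3/2}\delta^3$ by \eqref{kernel}. If $\delta=\ell^{-1/2}$, use H\"older's inequality in $L^\infty\times L^\infty\times L^1$. Otherwise use $L^2\times L^\infty\times L^2$. We obtain
\begin{equation}\label{near1}
\Big|\int\chi w_1w_2w_3\,dx\Big|\la T^{-3}+R_1^{-1+\alpha}T^{-3/2}(R_1/T)^{3/2}\lesssim T^{-\frac52-\frac\gamma2+\alpha}.
\end{equation}
This also holds for $\ell\le1$, where $|w_3|\la\jb{x-x_0}^{-3}$. Integration in $s$ gives an acceptable contribution.

\subsection{Two packets, away from the observation time}

We now include the factor $1-\varphi((t-s)/\ell_0)$ in $\chi$. Take $\delta=\max(R_1/T,T^{-1/2})$ and $M=20$, and consider the term of $\JJ$ indexed by $(\fq,Q_1,Q_2,Q_3)$. Integrate by parts against its plane wave. Then use H\"older's inequality in $L^2_x\times L^2_x\times L^\infty_x$ and \eqref{kernel}. For any $z\in\fq$, the term is
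$$\lesssim\mu^Crt^{-3/2}c_{Q_1}c_{Q_2}\Big\langle\frac{\zeta_{Q_1}+\zeta_{Q_2}-\zeta_{Q_3}}\delta\Big\rangle^{-20}\Big\langle\frac{v_3(z)-v_{Q_3}}\delta\Big\rangle^{-3}\prod_{j=1,2}\Big\langle\frac{v_j(z)-v_{Q_j}}\delta\Big\rangle^{-20}.$$
Use Lemma~\ref{three} with a fixed power of $\mu$ in place of $\mu$. The product of the four brackets is at least $\mu^{-C}\jb{\Delta(z)/\delta}$. Sum over the cubes, averaging over $z\in\fq$. In rescaled variables this gives
\begin{equation}\label{master}
|\JJ|\lesssim\mu^Ct^{-3/2}\,T\delta^{-3}\int_{\mathcal D}\jb{\Delta/\delta}^{-3}C_1C_2\,dz,\qquad C_j(z)=\sum_{Q_j}c_{Q_j}\Big\langle\frac{v_j(z)-v_{Q_j}}\delta\Big\rangle^{-10}.
\end{equation}

\noindent\underline{The set $\mathcal D'$.}
Here $\int\jb{\Delta/\delta}^{-3}\la\delta^{9/4}$. By \eqref{cQ}, $C_j\la\delta^{3/2}$ and $\|C_1\|_{L^2}\la\delta^{3/2}R_1^{-1+\alpha}$. If $R_1\le\sqrt T$, use the pointwise bounds. Otherwise use Cauchy--Schwarz. We find
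$$T\delta^{-3}\int_{\mathcal D'}\jb{\Delta/\delta}^{-3}C_1C_2\la\begin{cases}T\delta^{9/4}=T^{-1/8}&\text{if }R_1\le\sqrt T,\\ T\delta^{9/8}R_1^{-1+\alpha}=R_1^\alpha\delta^{1/8}\le T^{\alpha-\gamma/8}&\text{if }R_1>\sqrt T.\end{cases}$$

\noindent\underline{The set $\mathcal D''$.}
Here no power of $T$ may be lost. Let $\rho_j=\max(\delta,1/R_j)$. By Cauchy--Schwarz,
$$C_j^2\lesssim\mu^C\sum_{\widetilde Q}\Big(\max_{Q\subset\widetilde Q}c_Q^2\Big)\Big\langle\frac{v_j-v_{\widetilde Q}}{\rho_j}\Big\rangle^{-5}.$$
Lemma~\ref{three} and the second bound of \eqref{cQ} give
$$\int_{\mathcal D''}\jb{\Delta/\delta}^{-3}C_j^2\lesssim\mu^C(\delta/\rho_j)^3R_j^{-2+2\alpha}\,\delta^2\rho_j^{5/4}.$$
Therefore
$$T\delta^{-3}\int_{\mathcal D''}\jb{\Delta/\delta}^{-3}C_1C_2\lesssim\mu^CT\delta^2\prod_{j=1,2}\rho_j^{-7/8}R_j^{-1+\alpha}.$$
Each factor of the product is at most $R_j^{\alpha-1/8}$. If $R_1\le\sqrt T$, then $T\delta^2=1$, and we obtain the second term of \eqref{goal}. If $R_1>\sqrt T$, then $\rho_1=\delta=R_1/T$, and we obtain $\mu^CR_1^\alpha\delta^{1/8}\le\mu^CT^{\alpha-\gamma/8}$.

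\subsection{A rough wave}

Let $w_1$ be rough. We have $\|w_2w_3\|_{L^2_x}\la t^{-3/2}$, by placing $w_3$ in $L^\infty$ if $t\ge4T$ and $w_2$ in $L^\infty$ otherwise. Hence
\begin{equation}\label{near2}
\int_{0\le t-s\le2T^{1-3\gamma}}\int|\chi w_1w_2w_3|\la T^{-\gamma}t^{-3/2}.
\end{equation}
In the far part, $\|w_3\|_\infty\la T^{5\gamma}t^{-3/2}$. If $w_2$ is rough or $R_2>\sqrt T$, then $\|w_2\|_2\lesssim T^{-1/3}$, and H\"older's inequality gives $T^{7\gamma-1/3+Cb}t^{-3/2}$. So let $w_2$ be a packet with $R_2\le\sqrt T$.

Mollify the profile of $w_1$ in time, at scale $T^{1/10}$. The error is $O(T^{-1/10})$ in $L^1L^2$, which is acceptable. We may thus assume that the space-time spectrum of $w_1$ lies within $O(T^{-1/10})$ of its surface. Take $\delta=T^{-1/2}$ and $\Gamma=\tau^2-c_1^2|\xi|^2$. Let $\Omega$ be the set of rescaled points of the region of integration where
$$|\xi_2(z)|+|\xi_3(z)|\lesssim\lambda,\qquad|\Gamma(\zeta_3-\zeta_2)-1|\la T^{-1/10}.$$

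If $\fq$ does not meet $\Omega$, every term $(\fq,Q_2,Q_3)$ is negligible, except when $Q_3$ is near the origin and $|v_3-v_{Q_3}|\ge T^{-1/10}$ on $\fq$. In that case $|w_{3,Q_3}|\lesssim T^{-1}t^{-3/2}$ by \eqref{kernel}. These terms total $O(T^{-1+2\gamma}t^{-3/2})$.

The other cubes lie in a set of the same form as $\Omega$. Let $\kappa>0$ be small, depending only on $c$; recall that $\gamma\ll\kappa$. The set $\{|v_2-v_3|\le T^{-\kappa}\}$ has measure $O(T^{-3\kappa})$. Outside it, apply Lemma~\ref{two}(ii) in the direction $e_3$, along which $\zeta_3$ is constant. By uniformity and \eqref{sublevel},
$$|\Omega|\lesssim T^{-3\kappa}+T^{C\kappa-1/40}\lesssim T^{-2\kappa}.$$
These cubes therefore contribute at most
$$\|w_1\|_{L^2(I_T\times\R^3)}\|w_2w_3\|_{L^\infty}(T^4|\Omega|)^{1/2}\la T^{7\gamma-\kappa}t^{-3/2}.$$
This completes the proof of \eqref{goal}.

\section{Localization and $L^2$ estimates}\label{secloc}

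\subsection{Proof of \eqref{b3}}

We show that, for $F$ as in \eqref{source}, $T^b\II F$ is a bounded multiple of an atom of scale $T$. The $L^\infty$ bound has just been proved, and $\|F\|_{L^1\HH^{N_1}}\la T^{-1/2}$. Since $b\ll\alpha$, it remains to show that
\begin{equation}\label{L2goal}
\Big\|\int_0^te^{is\omega_3(D)}(\chi w_1w_2)\,ds\Big\|_2\la T^{-1+\alpha/2}.
\end{equation}
If one wave is rough or has scale above $\sqrt T$, its $L^2$ norm is $O(T^{(-1+\alpha)/2})$. Placing the other in $L^\infty$ gives \eqref{L2goal}.

Otherwise take $\delta=T^{-1/2}$ and $r=\sqrt T$. The cubes $\fq$ meeting $\{s=t\}$ contribute $\la rT^{-3/2}=T^{-1}$ in total. For the cubes contained in $\{s<t\}$, consider
$$h=\int e^{is\omega_3(D)}(\psi_\fq\chi\,w_{1,Q_1}w_{2,Q_2})\,ds,\qquad\|h\|_2\la r^{5/2}T^{-3}=T^{-7/4}.$$
Let $z$ be the rescaled centre of $\fq$. The function $h$ is negligible unless
$$|\zeta_j(z)-\zeta_{Q_j}|\la\delta\quad(j=1,2),\qquad|\Phi(\xi_1(z),\xi_2(z))|\la\delta.$$
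By Lemma~\ref{two}(i) and uniformity, there are $\la\delta^{-3}$ such terms.

They are almost orthogonal. Indeed, let $v_*=\nabla\omega_3(\xi_{Q_1}+\xi_{Q_2})$. Up to negligible errors, $h$ has frequency within $\la\delta$ of $\xi_{Q_1}+\xi_{Q_2}$, and is located within $\la r$ of $x_\fq-s_\fq v_*$. So two terms with a non-negligible scalar product satisfy
$$|z-z'-(s-s')(1,v_*)|\la\delta,\qquad|(\zeta_1+\zeta_2)(z)-(\zeta_1+\zeta_2)(z')|\la\delta.$$
If $z,z'$ lie in one small ball, Lemma~\ref{two}(i) gives $|z-z'|\la\delta$. There are $\la1$ small balls. The sum therefore has norm $\la\delta^{-3/2}T^{-7/4}=T^{-1}$.

\subsection{Proof of \eqref{b4} and \eqref{b5}}

The bound \eqref{b5} follows from \eqref{dual} and Proposition~\ref{tri}, since $\lambda^{N_1+C}\log^CT\lesssim T^{b^2}$.

For \eqref{b4}, let $w_1$ be a packet or a rough wave. Let $w_2,w_3$ have frequency $\lesssim\lambda$, time support in $I_T$, and norm one in $\VV_{\nu_2},\VV_{\nu_3}$. It suffices to prove that
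\begin{equation}\label{mixed}
\Big|\iint\chi_T\,w_1w_2\overline{w_3}\Big|\la T^{-\frac12-\frac1{20}}.
\end{equation}
The square of the quadratic variation is at most twice the product of the supremum and the total variation. So if $w_1$ is rough, or has scale above $T^{3/5}$, then $\|w_1\|_{\VV_{\nu_1}}\lesssim T^{-3/5+\gamma}$. Proposition~\ref{tri} then applies.

Otherwise take $\delta=T^{-2/5}$ and $r=T^{3/5}$. By \eqref{mod}, the parts of $w_2,w_3$ with modulation above $\delta$ contribute $\la T^{-3/2}T^{1/5}T^{1/2}$. The other parts are superpositions of free waves multiplied by $e^{is\tau}$, with $|\tau|\lesssim\delta$ and total mass $O(\log T)$. We may therefore assume that $w_2,w_3$ are of this form, with data of norm one.

Localize all frequencies to small cubes of side $\lambda^{-C}$. A nonresonant triple of cubes is negligible, by integration in time. For any other triple, Lemma~\ref{triple} and uniformity show that the velocity of $w_1$ is $\lambda^{-C}$-separated from that of $w_2$ or from that of $w_3$. After conjugation we may assume that it is $w_2$.

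Decompose the data of $w_2$ smoothly into frequency cubes of side $\delta$ and spatial cubes of side $r$. This gives $w_2=\sum_Pw_P$. Each $w_P$ has space-time frequency $\zeta_P+O(\delta)$, and is negligible outside a tube of width $\la r$ with direction $(1,v_P)$. There are numbers $d_P$ with $\sum d_P^2\lesssim1$, such that every partial sum satisfies $\|\sum w_P\|_2^2\lesssim\sum d_P^2$.

On a cube $\fq$, the term $P$ is negligible unless its tube meets $\fq$ and $\zeta_1(z)+\zeta_P$ is within $\la\delta$ of the third surface there. By Lemma~\ref{two}(ii) and \eqref{sublevel}, each $P$ is retained by $\la\delta^{-3/4}$ cubes. So the retained part of $w_2$ has squared $L^2_{s,x}$ norm $\la r\delta^{-3/4}=T\delta^{1/4}$. The left side of \eqref{mixed} is thus
$$\la T^{-3/2}(T\delta^{1/4})^{1/2}T^{1/2}=T^{-\frac12-\frac1{20}}.$$

\section{Energy estimates for the Maxwell part}\label{secmax}

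We turn to Proposition~\ref{energy}. Let $I=[T,T']\subset[T,2T]\cap[0,t_*]$. Put
$$\EE=\sup_I\|U\|_{H^N},\qquad Z=\jb D^NU,\qquad Z_\nu=\pi_\nu(D)Z.$$
All $\VV$ norms are now taken on $I$. With $\|U\|_{H^N}^2=\sum_{|\beta|\le N}\|\partial^\beta U\|_2^2$, we shall prove that
\begin{equation}\label{incr}
\|U(T')\|_{H^N}^2-\|U(T)\|_{H^N}^2\lesssim_NT^{-\theta/8}\EE^2
\end{equation}
when $T$ is larger than a constant depending on $N$. The usual energy inequality covers the earlier times, so \eqref{incr} implies the proposition. The computations are justified by the standard regularization.

\subsection{Preliminary estimates}

Let $d(t)=\|U(t)\|_{W^{1,\infty}}+T^{-1}$. Interpolating between the definition of $X_1$ and \eqref{str}, we find
\begin{equation}\label{d}
\|d\|_{L^\infty(I)}+\|d\|_{L^2(I)}\lesssim T^{-\theta/2}.
\end{equation}
By the Kato--Ponce commutator estimate \cite[\S3.6]{Tay},
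\begin{equation}\label{Z}
Z_\nu':=(\partial_t+i\omega_\nu(D))Z_\nu=-\pi_\nu(D)\mathcal A(U)Z+O_{L^2}(d\EE),\qquad\|Z'_\nu\|_{H^{-1}}\lesssim d\EE.
\end{equation}
A \emph{low factor} is a component $g$ of $m(D)\pi_{\nu_0}(D)U$, where $m$ is a Mikhlin symbol supported in $|\xi|\lesssim\lambda$. Put $g'=(\partial_t+i\omega_{\nu_0}(D))g$. By \eqref{mikh}, $\|g\|_\infty\lesssim\lambda d$ and $\|g'\|_\infty\lesssim\lambda d^2$. For $w_2,w_3$ of frequency $\lesssim K$ we also have
\begin{equation}\label{gain}
\Big|\int_I\int g\,w_2\overline{w_3}\Big|\lesssim\lambda^CK^{2/3}T^{-\theta/4}\|w_2\|_{\VV_{\nu_2}}\|w_3\|_{\VV_{\nu_3}}.
\end{equation}
Indeed, the integral is linear in $V$. On $X_0$ it is bounded by Proposition~\ref{tri}. On $X_1$ it is bounded through $\|g\|_{L^1(I,L^\infty)}\lesssim T^{-1/3}$. Interpolation gives \eqref{gain}.

Next let $h(K)=\max_\nu\max_{K'\le K}\|P_{K'}Z_\nu\|_{\VV_\nu}$. We claim that
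\begin{equation}\label{lowV}
h(K)\lesssim\EE\qquad\text{for }K\sim\lambda.
\end{equation}
Decompose the quadratic terms of \eqref{Ueq} dyadically. Those with both frequencies above $\lambda$ are $O(T^{-10}\EE)$ in $H^{N-1}$. In the others, put the $N$ derivatives on the factor of higher frequency, and use \eqref{dual} and \eqref{gain}. This gives $h(K)\lesssim\EE+T^{-\theta/8}h(8K)$. Also $h(K)\lesssim T^2\EE$ by \eqref{Z}. A bounded number of iterations proves \eqref{lowV}.

\subsection{Nonresonant phases}

Let $m(\eta,\xi)$ be supported in $|\eta|\lesssim\lambda\ll|\xi|$, with $|\partial_\eta^\beta\partial_\xi^{\beta'}m|\lesssim\lambda^C|\xi|^{-|\beta'|}$ up to a fixed order. Set
$$\mathcal B_m(g,f)=\iint e^{ix\cdot(\xi+\eta)}m\,\widehat g(\eta)\widehat f(\xi)\,d\eta\,d\xi,\qquad\Phi=\omega_{\nu'}(\xi+\eta)-\omega_\nu(\xi)-\omega_{\nu_0}(\eta).$$
If $\nu\ne\nu'$, then $|\Phi|\gtrsim|\xi|$. If $\nu=\nu'$ is acoustic, then
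$$|\Phi|\ge\sqrt{1+c^2|\eta|^2}-c|\eta|\gtrsim1/\lambda,\qquad|\partial_\eta^\beta\partial_\xi^{\beta'}\Phi|\lesssim\lambda|\xi|^{-|\beta'|}.$$
So $f\mapsto\mathcal B_{m/\Phi}(g,f)$ is a pseudodifferential operator with symbol in $S^{-1}_{1,0}$ in the first case and in $S^0_{1,0}$ in the second. The seminorms that we need are $O(\lambda^C\|g\|_\infty)$. In both cases,
\begin{equation}\label{nf}
(\partial_t+i\omega_{\nu'}(D))\mathcal B_{m/\Phi}(g,Z_\nu)=i\mathcal B_m(g,Z_\nu)+\mathcal B_{m/\Phi}(g',Z_\nu)+\mathcal B_{m/\Phi}(g,Z_\nu').
\end{equation}
The second term on the right is $O(\lambda^Cd^2\EE)$ in $L^2$. So is the third if $\nu\ne\nu'$, by \eqref{Z}.

\subsection{The Maxwell modes}

We claim that
\begin{equation}\label{maxV}
\mathcal M:=\max_{\nu'\text{ Maxwell}}\ \sup_K\|P_KZ_{\nu'}\|_{\VV_{\nu'}}\lesssim\EE.
\end{equation}
By \eqref{constr}, the nonlinearity of the $u$ equation is a gradient. So a Maxwell mode is forced only by the term $nu$. This term lies in $L^\infty H^N$, hence $\mathcal M$ is finite. By \eqref{lowV} we may take $K\gg\lambda$. If both factors of $nu$ have frequency above $\lambda$, the product is $O(T^{-10}\EE)$ in $H^N$. Otherwise one is a low factor, and the other has frequency $\sim K$ and some mode $\nu$.

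If $\nu$ is a Maxwell mode, the high factor is $u$, and this gains $K^{-1}$. By \eqref{dual} and \eqref{gain}, the contribution is $O(T^{-\theta/8}\mathcal M)$, which can be absorbed.

If $\nu$ is acoustic, the source has the form $\mathcal B_m(g,Z_\nu)$. By \eqref{nf}, it is removed by the corrector $\mathcal B_{m/\Phi}(g,Z_\nu)$, up to $O(\EE)$ in $L^1L^2$. By \eqref{d} and \eqref{nf}, the profile of the corrector is $O(\EE)$ in $L^\infty(I,L^2)\cap H^1(I,L^2)$. This space embeds in $\VV$: cut $I$ into intervals of length about one, and add the squares of the variations and of the suprema on each. This proves \eqref{maxV}.

\section{Energy estimates for the acoustic part}\label{secac}

Since \eqref{Ueq} is symmetric hyperbolic, $\frac d{dt}\|U\|_{H^N}^2$ is a combination of integrals
$$\int\partial^{\beta_1}U_i\,\partial^{\beta_2}U_j\,\partial^{\beta_3}U_k,\qquad\max|\beta_l|\le N,\quad\sum|\beta_l|\le2N+1.$$
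At most one of the three factors is a component of $E$ or $B$. If the frequencies are $\mu\lesssim K\sim K'$, the derivatives cost at most $\mu K^{2N}$.

The terms with all frequencies above $\lambda$ are thus $O(T^{-10}\EE^2)$. Those with all frequencies $\lesssim\lambda$ have time integral $O(T^{-\theta/8}\EE^2)$, by \eqref{gain} and \eqref{lowV}. The remaining terms have the form
$$\int_I\langle\mathcal B_m(g,Z_\nu),Z_{\nu'}\rangle\,dt.$$

\medskip\noindent\underline{Two Maxwell modes.}
One of the two high factors is $n$ or $u$, so we gain $K^{-1}$. By \eqref{gain} and \eqref{maxV}, the integral is $\lesssim\lambda^CT^{-\theta/4}\EE^2\sum_KK^{-1/3}$.

\medskip\noindent\underline{Two different modes.}
Use \eqref{nf} and integrate by parts in time. The operator has order $-1$, so it absorbs the derivative lost in \eqref{Z}, on either side. The result is $\lesssim\lambda^C(\|d\|_{L^\infty}+\|d\|_{L^2}^2)\EE^2$.

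\medskip\noindent\underline{Twice the same acoustic mode.}
Proceed in the same way, and set $M=\pi_\nu(D)\mathcal B_{m/\Phi}(g,\pi_\nu(D)\,\cdot\,)$. Everything is bounded as before, except
$$\langle M\mathcal A(U)Z,Z\rangle+\langle MZ,\mathcal A(U)Z\rangle=\langle[M,\mathcal A(U)]Z,Z\rangle+O(\lambda^Cd^2\EE^2).$$
Write $\mathcal A(U)=\sum_iU_i\mathcal A_i(D)$, where the $\mathcal A_i(D)$ are skew-adjoint first order operators with constant coefficients. Then
$$[M,U_i\mathcal A_i(D)]=[M,U_i]\mathcal A_i(D)+U_i[M,\mathcal A_i(D)].$$
The first term has norm $O(\lambda^Cd^2)$ on $L^2$. This is the Calder\'on--Coifman--Meyer estimate $\|[M,a]\nabla f\|_2\lesssim\|a\|_{W^{1,\infty}}\|f\|_2$, valid for symbols in $S^0_{1,0}$ \cite[\S3.6, \S4.1]{Tay}.

For the second term, recall that $\pi_\nu$ has rank one. So the principal symbol of $M$ is a scalar multiple of the projection on $(\varepsilon_\nu,\xi/|\xi|,0,0)$, by \eqref{eig}. This vector is an eigenvector of every $\mathcal A_i(\xi)$. The principal symbols therefore commute, and the second term also has norm $O(\lambda^Cd^2)$.

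In view of \eqref{d}, this proves \eqref{incr} and Proposition~\ref{energy}.

\section{Scattering and optimality}\label{secscat}

The series in \eqref{fix} converge in $X_0$, and the profile of each term is constant for $t\ge2T$. So $e^{-tL}V(t)$ converges in $\HH^{N_1}$. It is bounded in $\HH^N$. Hence its limit lies in $\HH^N$, and the convergence holds in $\HH^s$ for $s<N$.

For the lower bound, the energy density
$$e=\tfrac12(1+n)|u|^2+c^2\big(\tfrac12n^2+\tfrac16n^3\big)+\tfrac12(|E|^2+|B|^2)\sim|U|^2$$
obeys a conservation law with flux $O(|U|^2)$. So $\int_{|x|\le R+Ct}e\,dx$ is nondecreasing if $C$ is large. For nonzero data it is positive at $t=0$ when $R$ is large. H\"older's inequality on this ball bounds $(R+Ct)^{3(\frac12-\frac1p)}\|U(t)\|_p$ from below. Theorem~\ref{main} is proved.

\section{Appendix: analytical tools}

\subsection{Sublevel sets}

Let $f$ be real valued. If $|f^{(k)}|\ge\sigma$ on an interval, respectively if $\nabla^2f\ge\sigma$ on a disc of $\R^2$, then
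\begin{equation}\label{sublevel}
|\{|f|\le\delta\}|\lesssim(\delta/\sigma)^{1/k},\qquad\text{respectively}\qquad|\{|f|\le\delta\}|\lesssim\delta/\sigma.
\end{equation}
The first bound is van der Corput's. For the second, use polar coordinates about the minimum point, in which $\partial_rf\ge\sigma r$.

\subsection{Dispersive estimates}

Let $m$ be a Mikhlin symbol supported in $|\xi|\le\mu$, and let $k(\ell,x)=\int e^{i(x\cdot\xi-\ell\omega(\xi))}m\,d\xi$. Then
\begin{equation}\label{disp}
|k(\ell,x)|\lesssim\mu^C\jb\ell^{-3/2}.
\end{equation}
For $|\xi|\gtrsim1$ this is stationary phase. A dyadic shell $|\xi|\sim h\le1$ contributes $O(h^3\jb{\ell h^2}^{-M})$, unless $|x|\sim\ell h$. That happens for $O(1)$ shells, each of which contributes $O(\ell^{-3/2})$.

Let $k_Q$ be the part of $k$ coming from a cube of side $\delta\le1$. Assume $\ell\delta^2\ge\sigma$, with $\sigma\le1$. Then
\begin{equation}\label{kernel}
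|k_Q(\ell,x)|\lesssim\mu^C\ell^{-3/2}\Big\langle\frac{\sigma|x/\ell-v_Q|}\delta\Big\rangle^{-M}.
\end{equation}
Here $M=3$ for the $O(1)$ cubes near the origin, and $M$ is arbitrary for the others. By \eqref{disp} we may assume $h:=|x/\ell-v_Q|/\delta\gg1$. Away from the origin, integration by parts gives $\delta^3(\ell\delta^2h)^{-M}$. Near the origin, integration by parts on each dyadic shell gives the total $(\ell\delta h)^{-3}$. Both bounds imply \eqref{kernel}. Once the plane wave of $Q$ is factored out, each derivative in $(\ell,x)$ gains a factor $\delta$.

\subsection{Functions of bounded quadratic variation}

Multiplication by the indicator of an interval is bounded on $\VV$. Testing against step functions gives
\begin{equation}\label{dual}
\Big\|\int_{t_0}^te^{-i(t-s)\omega_\nu(D)}F\,ds\Big\|_{\VV_\nu}\lesssim\sup_{\|w\|_{\VV_\nu}\le1}\Big|\iint F\overline w\Big|.
\end{equation}
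Let $w$ be supported in a time interval of length $O(T)$. Decompose it dyadically according to the modulation $|\tau-\omega_\nu(\xi)|\sim\sigma$, grouping together all $\sigma\le1/T$. Then (see \cite{HHK})
\begin{equation}\label{mod}
\|w_\sigma\|_{L^2_{t,x}}\lesssim\sigma^{-1/2}\|w\|_{\VV_\nu}.
\end{equation}
By Cauchy--Schwarz, $w_\sigma=\int_{|\tau|\lesssim\sigma}e^{it\tau}e^{-it\omega_\nu(D)}f_\tau\,d\tau$ with $\int\|f_\tau\|_2\,d\tau\lesssim\|w\|_{\VV_\nu}$.

On a unit cube of frequencies $\lesssim K$, the kernel of $e^{-it\omega_\nu(D)}$ is $O(\jb{t/K}^{-1})$, by stationary phase in the two directions orthogonal to the centre of the cube. It is also $O(K^C|t|^{-3/2})$. Its supremum thus has time integral $O(K\log2K)$. The $TT^*$ argument gives an $L^2_tL^\infty_x$ bound for free waves on each cube. Use it for $\sigma\le1$, and use Bernstein's inequality and \eqref{mod} for $\sigma>1$. For $w$ of frequency $\lesssim K$ we obtain
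\begin{equation}\label{str}
\sum_\sigma\Big\|\Big(\sum_{Q\text{ unit cube}}\|w_{\sigma,Q}\|_{L^\infty_x}^2\Big)^{1/2}\Big\|_{L^2_t}\lesssim K^{1/2}\log^2(2TK)\,\|w\|_{\VV_\nu}.
\end{equation}

\subsection{A trilinear estimate}

We use the following case of Duncan's algebraic Brascamp--Lieb inequality~\cite{Dun}. Let $\Sigma$ be a smooth open subset of a three-dimensional real algebraic variety in $\R^6$, and let $B_1,B_2,B_3:\R^6\to\R^2$ be linear. Then, for $f_j\ge0$,
$$\int_\Sigma\prod_jf_j(B_jx)\,\frac{d\mathrm{vol}(x)}{\mathrm{BL}(x)}\lesssim\prod_j\|f_j\|_2.$$
Here $\mathrm{BL}(x)$ is the best constant in $\int_{T_x\Sigma}\prod f_j\circ B_j\le\mathrm{BL}(x)\prod\|f_j\|_2$. The implicit constant depends only on the degree of the variety.

Fix a unit vector $\mathbf n$ and the components $\xi_j\cdot\mathbf n$, and write $\xi_j'\in\R^2$ for the other components. In the variables $(\omega_1,\xi_1',\omega_2,\xi_2')$, the set $\{\Phi=\tau\}$ is open in an intersection of three quadrics. This intersection is transversal where
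$$\Lambda:=\big|\big((v_1-v_3)\times(v_2-v_3)\big)\cdot\mathbf n\big|=\Big|\frac{m_3-m_1-m_2}{m_1m_2m_3}\Big|\,|(\xi_1\times\xi_2)\cdot\mathbf n|$$
is nonzero. For the tangent planes, a linear change of the variable $\xi'$ reduces the inequality to that of Loomis and Whitney. It shows that the constant, for the measure $\delta_0(\Phi-\tau)\,d\xi_1'\,d\xi_2'$, is $\Lambda^{-1/2}$. Hence, uniformly in $\tau$ and in the fixed components,
\begin{equation}\label{LW}
\iint\Lambda^{1/2}\,\delta_0(\Phi-\tau)f_1(\xi_1')f_2(\xi_2')f_3(\xi_1'+\xi_2')\,d\xi_1'\,d\xi_2'\lesssim\prod_j\|f_j\|_{L^2(\R^2)}.
\end{equation}

\begin{prop}\label{tri}
Let $w_1,w_2,w_3$ be supported in a time interval of length $O(T)$. Suppose that their frequencies are $\lesssim K$, and that the frequency of $w_1$ is at most $\mu$, where $\mu\ge1$. Then
$$\Big|\iint w_1w_2\overline{w_3}\Big|\lesssim\mu^CK^{1/2}\log^C(2TK)\prod_j\|w_j\|_{\VV_{\nu_j}}.$$
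\end{prop}

\begin{proof}
Suppose first that one factor has modulation $\gtrsim c_0/\mu$. Split $w_1$ into $O(\mu^3)$ unit cubes, so that the unit cubes of $w_2$ and $w_3$ are paired. Estimate the factor of high modulation by \eqref{mod}, another by \eqref{str}, and the last in $L^\infty L^2$.

In the remaining part $|\Phi|\le c_0/\mu$. Two of the frequencies, say $\xi_i,\xi_j$, are then comparable to the largest one, of dyadic size $1\lesssim K'\lesssim K$. Decompose dyadically in the angle $\phi$ between the lines $\R\xi_i$ and $\R\xi_j$. The region $\phi\le1/(TK)$ contributes $O(T(K^3\phi^2)^{1/2})=O(K^{1/2})$ for each triple of modulations, by Cauchy--Schwarz.

For larger $\phi$, use the superposition following \eqref{mod}. It suffices to bound the form
$$\iint\delta_0(\Phi-\tau)f_1(\xi_1)f_2(\xi_2)f_3(\xi_1+\xi_2)\,d\xi_1\,d\xi_2,$$
restricted to given $K'$ and $\phi$, by $K'^{1/2}\prod\|f_l\|_{L^2(\R^3)}$.

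By Cauchy--Schwarz in $f_i,f_j$, we may assume that $\xi_i$ lies in a double cone of aperture $\phi/100$, and that $\xi_j$ is within an angle $O(\phi)$ of its axis. Fix an orthonormal basis of the plane orthogonal to this axis. At each point, one of its two vectors $\mathbf n$ satisfies $|(\xi_1\times\xi_2)\cdot\mathbf n|\gtrsim K'^2\phi$. By \eqref{mass}, $\Lambda\gtrsim\phi$ there. So \eqref{LW} bounds each slice by $\phi^{-1/2}$ times the product of the $L^2(\R^2)$ norms. The components $\xi_l\cdot\mathbf n$ range over intervals of length $O(K'\phi)$. Integrating over them costs $(K'\phi)^{1/2}$, by Young's inequality. The product of the two factors is $K'^{1/2}$, and the dyadic sums cost only logarithms.
\end{proof}

\end{document}
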